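\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sh}{Sh}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\CX}{\mathcal X}
\newcommand{\CV}{\mathcal V}
\newcommand{\CO}{\mathcal O}
\newcommand{\CG}{\mathcal G}
\newcommand{\CY}{\mathcal Y}
\newcommand{\tV}{\widetilde V}
\newcommand{\tCV}{\widetilde{\mathcal V}}

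\title[Algebraic independence of $v$-adic values of $G$-functions]{Algebraic independence of the $v$-adic values of $G$-functions centered at a smooth fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a one--parameter family of abelian surfaces over $\Q$ with a fiber that is isogenous over $\Q$ to the square of an elliptic curve, and the $G$-functions centered at that fiber. We prove that at every place $v$, and at every rational point of a fixed $v$-adic disc whose fiber has no extra endomorphisms, two of the values of these $G$-functions are algebraically independent. Nothing is assumed about the height of the point or about the reduction at $v$. The result extends to curves in orthogonal Shimura varieties. The proof runs Baker's method on Hecke orbits in an auxiliary Shimura variety of large dimension.
\end{abstract}

\maketitle

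\section{Introduction}

The general theory of $G$-functions, begun by Siegel and developed by Bombieri \cite{Bom} and Andr\'e \cite{And89}, excludes relations of bounded degree among their values, at points that are very close to the center in terms of their height. Unlike the theory of $E$-functions, it does not prove that any value is transcendental.

For Picard--Fuchs equations this theory has mostly been used in the opposite direction: a fiber with extra endomorphisms forces relations among the values, and these bound its height. Papas \cite{Pap} carries this out for $G$-functions centered at a smooth fiber of a family of abelian surfaces. He constructs relations at archimedean places, at places of good reduction and, conditionally, at places of bad reduction. His goal, the Zilber--Pink conjecture, has since been reached in the preprints \cite{OAa}, for curves in $\mathcal A_2$, and \cite{OAb}, in general; see \cite{DO} for an announcement of the latter result by Alp\"oge and a collaborator.

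These results describe where geometric relations occur. They leave open the question with which the subject began, namely whether the values are independent elsewhere. The period conjectures of Grothendieck and Andr\'e \cite{And95,AF} lead one to expect that they are.

Chudnovsky \cite{Chu} proved that an elliptic curve has two algebraically independent periods. Andr\'e \cite{And96} recast this as a theorem on hypergeometric $G$-functions, with a $p$-adic counterpart that relies on Tate's uniformization. For a smooth center, however, the archimedean values are bilinear in the periods of two different fibers, so that neither this theorem nor W\"ustholz's analytic subgroup theorem \cite{HW} applies. At finite places there is in general no uniformization. We prove an analogue of Chudnovsky's theorem in this setting, by an argument that is the same at all places.

\subsection{Families of abelian surfaces}

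Let $\CX\to C$ be a family of principally polarized abelian surfaces over a smooth curve, defined over a number field $K$. Fix $s_0\in C(K)$, a local parameter $x\in K(C)$ at $s_0$, and a basis of $H^1_{dR}(\CX/C)$ near $s_0$. Let $Y(x)\in M_4(K[[x]])$ be the solution of the Picard--Fuchs system with $Y(0)=I_4$. Its entries are the $G$-functions of \cite{Pap}.

Call an endomorphism \emph{special} if it has trace zero and is fixed by the Rosati involution. An embedding $v:\Qb\hookrightarrow\CC_v$, where $\CC_v$ is $\CC$ or $\CC_p$, will be called a place, and $\Q_v$ denotes $\R$ or $\Q_p$. In \S\ref{sec:discs} we attach to each $v$ a disc $D_v=\{|x|_v<r_v\}$ around $s_0$ on which $Y$ converges. The radius $r_v>0$ depends only on the family and on the place of $K$ below $v$, and equals $1$ for almost all of these places.

\begin{theorem}\label{thm:main}
Assume that $\CX_{s_0}$ has two linearly independent special endomorphisms defined over $K$. Let $v$ be any place, and let $s\in C(\Qb)\cap D_v$ satisfy $\End_{\Qb}(\CX_s)=\Z$ and $K(s)\subset\Q_v$. Then two of the entries of $Y(x(s))\in M_4(\Q_v)$ are algebraically independent over $\Q$.
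\end{theorem}

The assumption on the center holds at an $E^2$-point, or at a point with quaternionic multiplication, whose endomorphisms are defined over $K$. If $K=\Q$ and the family is Hodge generic, all but finitely many $s\in C(\Q)$ have $\End_{\Qb}(\CX_s)=\Z$ \cite{CT}, and the theorem applies to each of them at every place of proximity. For example, one may take the Jacobians of $w^2=u^6+xu+1$, centered at $x=0$. By \cite{Zar}, the theorem then applies at every rational point of $D_v$ for which the sextic has Galois group $S_6$.

The proof uses the following linear statement, which is obtained along the way.

\begin{theorem}\label{thm:linear}
Let $[\lambda]$ be the de Rham matrix of a nonzero special endomorphism of $\CX_{s_0}$. Let $v$ be any place, and let $s\in C(\Qb)\cap D_v$ satisfy $\End_{\Qb}(\CX_s)=\Z$. Then every nonzero $\Qb$-linear form on the five-dimensional space of self-adjoint endomorphisms of $H^1_{dR}(\CX_s)$ of trace zero takes a transcendental value at $Y(x(s))[\lambda]Y(x(s))^{-1}$.
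\end{theorem}

Both results are cases of Theorem \ref{thm:general}, on curves in orthogonal Shimura varieties.

\subsection{The method}

The threefold $\mathcal A_2$ is attached to a quadratic lattice $V$. We replace $V$ by $V\oplus\Z^r$ with $r$ large. In the larger Shimura variety the center is fixed by a large definite group $I$, which acts on its $v$-adic neighborhood. Under this action, the Hecke translates of $s$ fall into large $v$-adic clusters. We mark the translates with horizontal vectors fixed by $I$. Each cluster then lies on one leaf of the Gauss--Manin foliation, and the coordinates of the marking are values of our $G$-functions.

If these values have transcendence degree at most one, we approximate them by algebraic numbers and construct a polynomial that vanishes to high order, along the leaves, at all translates of a given level. A Schwarz lemma on the clusters and the product formula raise the level in the direction of the special endomorphisms of the center. Since the fiber at $s$ is generic, Galois conjugation supplies all other directions. The polynomial finally has more zeros than a Wronskian allows.

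The scheme of the proof is Baker's extrapolation on division points \cite{Bak}, with Hecke translates in their place. Hecke translates serve as auxiliary algebraic points in \cite{BDGP}. The use of algebraic approximations follows Roy and Waldschmidt \cite{RW}, and the Wronskian is Shidlovskii's. Enlarging the lattice is a standard device in the theory of these Shimura varieties \cite{MP}. The action of $I$ is a characteristic zero version of the one in Rapoport--Zink uniformization.

\subsection{Further directions}

The expected transcendence degree in Theorem \ref{thm:main} is $10$, and we obtain only $2$. The condition $K(s)\subset\Q_v$ ensures that each cluster lies in the $\Q_v$-points of a quadric, where a sharp Schwarz lemma is available. We have not removed it. For a center of type $E\times CM$, which has only one special endomorphism up to scalars, we obtain only Theorem \ref{thm:linear}.

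\subsection{Notation}

We write $h$ for the absolute logarithmic affine height. The adeles of $\Q$ away from $v$ are denoted by $\A^v$, and their finite part by $\A_f^v$. For a definite spin group $H$ we put $[H]=H(\Q)\backslash H(\A)$. This space and all compact groups carry their invariant probability measures.

\section{$G$-functions on orthogonal Shimura varieties}

\subsection{The general statement}

We refer to \cite{MP} for the following facts. Let $(V,Q)$ be a quadratic lattice of signature $(N-2,2)$, with $N\ge3$ and bilinear form $(\cdot,\cdot)$. Let $\Sh(V)$ be the Shimura variety of $\GSpin(V)$ at principal level $12$. It carries a quadratic bundle $\CV$ with flat connection, contained in the endomorphisms of $H^1_{dR}$ of the Kuga--Satake abelian scheme, and an isotropic Hodge line $\omega\subset\CV$. These objects are defined over $\Q$ and are Hecke equivariant. The period map defined by $\omega$ is \'etale onto the quadric of isotropic lines.

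Let $C\to\Sh(V)$ be a morphism over $\Qb$ from a smooth curve, and let $s_0\in C(\Qb)$. Changing $V$ in its genus, we identify it with the Betti lattice at $s_0$. A Hodge class $\lambda\in V$ at $s_0$ is an endomorphism of the Kuga--Satake variety, so it defines a $\Qb$-rational vector of $\CV_{s_0}$. For $s\in C(\Qb)\cap D_v$ we identify
\begin{equation}\label{eq:transport}
\CV_{s_0}\otimes\CC_v=\CV_s\otimes\CC_v
\end{equation}
by parallel transport. The matrix of \eqref{eq:transport} in algebraic bases consists of values of $G$-functions, and its entries lie in a finite extension of $\Q_v$. Fix an algebraic generator $\omega_s$ of the Hodge line at $s$.

We call $s$ \emph{generic} if, for some $\ell_0$, the image of its Galois representation in $\prod_{\ell>\ell_0}\SO(V)(\F_\ell)$ contains the image of $\prod_{\ell>\ell_0}\Spin(V)(\F_\ell)$. This does not depend on the field of definition.

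\begin{theorem}\label{thm:general}
Let $v$ be any place and let $s\in C(\Qb)\cap D_v$ be generic.
\begin{enumerate}
\item If $\lambda\ne0$ is a Hodge class at $s_0$ and $e\in\CV_s$ is nonzero and algebraic, then $(e,\lambda)$ is transcendental.
\item Assume that $N\ge5$, and that $\lambda_1,\lambda_2$ are linearly independent Hodge classes at $s_0$ such that $(\omega_s,\lambda_1)$ and $(\omega_s,\lambda_2)$ are linearly dependent over $\Q_v$. Then the matrix of \eqref{eq:transport} has two algebraically independent entries.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:linear}]
Take for $V$ the self-adjoint endomorphisms of $H^1(\CX_{s_0},\Z)$ of trace zero, so that $N=5$ and $\GSpin(V)=\mathrm{GSp}_4$. Pass to an \'etale cover of $C$ to obtain a level structure. The map \eqref{eq:transport} is conjugation by $Y(x(s))$. If $\End_{\Qb}(\CX_s)=\Z$, the Galois image is open in $\mathrm{GSp}_4(\widehat\Z)$ by Serre's theorem \cite{Ser}, so $s$ is generic. In Theorem \ref{thm:main} we may take $\omega_s$ rational over $K(s)$, and then both numbers $(\omega_s,\lambda_i)$ lie in $\Q_v$.
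\end{proof}

\subsection{The auxiliary variety and the discs}\label{sec:discs}

Fix $r\ge1000N$ such that $n=N+r$ is odd. Let $\tV=V\oplus\Z^r$, with the sum of squares on $\Z^r$. Put $G=\Spin(\tV_\Q)$, and let $\mathcal K\subset G(\A_f)$ be the subgroup of level $12$. Let $M$ be the geometric component of $\Sh(\tV)$ containing the image of $C$. It has dimension $m=n-2$ and carries the bundle $\tCV$.

For archimedean $v$, let $D_v$ be any disc around $s_0$ on which $x$ is a coordinate. For $v$ above $p$, we require in addition that $\CV$ have a horizontal basis on $D_v$, and that $D_v$ reduce to a single point in the following sense. The Kuga--Satake family of $\tV$, principally polarized by Zarhin's trick, maps $M$ to a Siegel moduli space of level $3$ or $4$ prime to $p$. We ask that the image of $D_v$ lie in the tube of one closed point of an integral toroidal compactification \cite{FC}. All sufficiently small discs have these properties, and for almost all $v$ so does the open unit disc. We impose the same conditions for the lattice $V\oplus\Z$.

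The level covers prime to $p$ are Kummer covers along the toroidal boundary, and a unit on a polydisc has roots of all orders prime to $p$. Hence a polydisc mapping into one tube lifts to the tower of all levels prime to $p$. For archimedean $v$ we use the whole tower. In either case, we lift $D_v$ starting from the point above $s_0$ defined by its Betti lattice. This gives a point $\tilde s$ above $s$, and it identifies $V\otimes\Z_\ell$ with the $\ell$-adic fiber at $s$ for $\ell\neq p$.

For $\lambda_1\in V$, consider the following condition, over every sufficiently large number field.
\begin{enumerate}
\item[(G)] For some $\ell_0$, the Galois orbit of $\lambda_1$ in $\prod_{\ell>\ell_0}V/\ell V$ is a product $\prod O_\ell$, and each $O_\ell$ spans $V/\ell V$.
\end{enumerate}

\begin{prop}\label{prop:main}
Let $s\in C(\Qb)\cap D_v$. Let $S\subset V$ be a lattice of Hodge classes at $s_0$, of rank $\kappa$, containing a vector $\lambda_1$ that satisfies \textup{(G)}. Let $e=(e_1,\dots,e_\nu)$ be linearly independent vectors of $\CV_s\otimes\CC_v$, orthogonal to $S$, defined over a finite extension of $\Q_v$, and with algebraic Gram matrix. Then neither of the following cases occurs.

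\textup{Case 1:} $\kappa=\nu=1$ and $e$ is algebraic.

\textup{Case 2:} $\kappa=2$ and $\nu=N-2\ge3$; the coordinates of $e$ in $\CV_s$ have transcendence degree one; and the projection of $\omega_s$ to $S\otimes\CC_v$ is a multiple of a vector $\theta\in S\otimes\Q_v$ that spans an irrational line.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For a generic point, $O_\ell$ is the whole sphere through $\lambda_1$ when $\ell$ is large. So every nonzero Hodge class $\lambda$ at $s_0$ satisfies (G), and so does $(\lambda,1)\in V\oplus\Z$. If $(e,\lambda)$ were algebraic, some algebraic vector $(e,c)$ would be orthogonal to $(\lambda,1)$. This is Case 1 for $V\oplus\Z$, and (1) follows.

For (2), let $S=\Z\lambda_1+\Z\lambda_2$, and let $e$ be the transport of an algebraic basis of $S^\perp\subset\CV_{s_0}$. The hypothesis provides $\theta$. By (1), the tuple $e$ is not algebraic, and $(\omega_s,\lambda)\ne0$ for all nonzero $\lambda\in S$, so the line of $\theta$ is irrational. Since Case 2 does not occur, $e$ has transcendence degree at least two.
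\end{proof}

The rest of the paper proves Proposition \ref{prop:main}. We assume that one of the two cases occurs, and in Case 1 we let $\theta$ be a generator of $S$. Thus $\omega_s=c\theta+\omega^\perp$ with $c\in\CC_v$ and $\omega^\perp\perp S$. We enlarge $K$ so that all the algebraic data are defined over it, and put $\Gamma=\Gal(\Qb/K)$.

\subsection{Coordinates}\label{sec:coordinates}

Let $\CY$ be the variety of triples $(y,l,e')$, where $y\in M$, $0\ne l\in\omega_y$, and $e'$ is a linearly independent $\nu$-tuple in $\tCV_y$ with the same Gram matrix as $e$. For fixed $(y,l)$, these tuples form a homogeneous space under $\SO(\tCV_y)$, of dimension greater than $\nu r$. The \emph{leaves} of $\CY$ are obtained by letting $(y,l)$ vary and keeping $e'$ horizontal. We write $\ord_P f$ for the order of vanishing of a function $f$ along the leaf through $P$.

At each place $w$ of $K$, the group $H^1_{dR}$ of a Kuga--Satake fiber has a natural norm. It is the Hodge norm if $w$ is archimedean. If $w$ is finite, it is given by the lattice attached to the semi-abelian model, that is, by the logarithmic de Rham bundle of \cite[Ch.~VI]{FC}. We give $\tCV$ and $\omega$ the induced norms. Let $\phi$ be a quasi-isogeny preserving the polarizations, with $d\phi$ and $d\phi^{-1}$ integral. It preserves these norms at archimedean $w$, and changes them by a factor at most $|d|_w^{-2}$ at finite $w$.

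A section of a tensor construction on $\tCV$ and $\omega$, once multiplied by a high power of a cusp form, extends across the toroidal boundary and vanishes there. Its norm on $M$ is then bounded at every place, and bounded by $1$ at almost all places. By the ampleness of $\omega$ on the Baily--Borel compactification, we may therefore choose finitely many bounded sections $x_i$ of a power $\mathcal L$ of $\omega$ that embed $M$ in projective space, and finitely many bounded sections $u_i$ that generate $\tCV^\vee\otimes\mathcal L^{b}$ for some $b$.

Trivializing $\omega$ by $l$, we regard the $x_i$ and the $u_i(e'_a)$ as functions on $\CY$. A polynomial in them has \emph{bidegree} $(k,L)$ if it is homogeneous of degree $k$ in the first group of variables and of degree $L$ in the second.

Take a homogeneous vector field on the cone over a principal affine open subset of $M$, and multiply it by a high power of the equation of the complement. It then preserves the ring $K[x_i]$ and, through the connection, the module generated by the $u_i$. We fix finitely many such derivations that span the tangent space of the leaf at every point of $\CY$. If $f$ has bidegree $(k,L)$ with $L\le k$, and $\partial^\alpha$ is a word of length at most $k$ in these derivations, then
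\begin{equation}\label{eq:derivatives}
\partial^\alpha f\ \text{ has bidegree }(O(k),L)\ \text{ and height at most } h(f)+O(k\log k).
\end{equation}

For $g\in G(\A_f^v)$, the translate $\tilde sg$ defines a point of $M(\Qb)$, by strong approximation. The fiber of $\tCV$ there is identified with $\tCV_s$. We put
\[
P(g,e')=(\tilde sg,\omega_s,e')\in\CY .
\]
This point depends only on $g$ modulo $\mathcal K$.

\subsection{The stabilizer of the center}

Put $H=\Spin(\Q^r)$ and $I=\Spin(S_\Q\oplus\Q^r)$. Both groups are definite. The group $I$ acts on $\tCV_{s_0}$, trivially on the orthogonal complement of $S\oplus\Z^r$. In particular it fixes $e$.

\begin{lemma}\label{lem:discs}
There are a compact open subgroup $\Omega\subset I(\Q_v)$, equal to $I(\R)$ if $v$ is archimedean, and an analytic neighborhood $\DD$ of $\CO=\Omega\theta$ in the quadric $\{z\in(S\oplus\Z^r)\otimes\CC_v: Q(z)=Q(\theta)\}$, with the following property. For all $g\in G(\A_f^v)$ and all tuples $e'$ in $\tCV_s\otimes\CC_v$ as above, there is an analytic map $\Psi_{g,e'}$ from $\DD$ to a leaf of $\CY$ such that
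\begin{equation}\label{eq:cluster}
\Psi_{g,e'}(t\theta)=P(t^{-1}g,t^{-1}e')\qquad\text{for } t\in I(\Q)\cap\Omega .
\end{equation}
The functions $x_i\circ\Psi_{g,e'}$ are independent of $e'$, the remaining coordinates are linear in $e'$, and all coefficients are bounded on $\DD$ uniformly in $g$.
\end{lemma}

\begin{proof}
Continue \eqref{eq:transport} to a horizontal frame of $\tCV$ near $\tilde s$. Let $\tilde s(z)$ be the point of the tower whose Hodge line, in this frame, is spanned by $cz+\omega^\perp$. Put
\[
\Psi_{g,e'}(z)=(\tilde s(z)g,\;cz+\omega^\perp,\;e').
\]
The bounds follow from \S\ref{sec:coordinates}, since $g$ does not change the norms at $v$.

If $v$ is archimedean, $I(\R)$ preserves the period domain, so $\tilde s(z)$ is defined near all of $\CO$. The identity \eqref{eq:cluster} is then the invariance of the complex uniformization under $t\in G(\Q)$.

Let $v$ be finite, and let $D\subset D_v$ be a closed disc containing $s_0$ and $s$. For $d\in D$, let $\tilde d$ be its lift, $\beta_d:\tCV_d\to\tCV_{s_0}$ the horizontal frame, and $\pi(d)=\beta_d(\omega_d)$ the period. The period map is \'etale and $D$ is affinoid. So the horizontal continuation of $\beta_d$ and the inverse of its period map exist on a ball of fixed radius around $\pi(d)$, analytically in $d$. If the radius is small, these balls lie in the same tube as $D$ and lift to the tower. This defines $\DD$. We choose $\Omega\subset\mathcal K_p$ small enough that $\Omega\pi(d)$ stays in these balls.

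For $t\in I(\Q)\cap\Omega$, compare two families of framed points of the tower, parametrized by $D$. The first is the point with period $t\pi(d)$, translated by $t\in G(\A_f^v)$. The second is $(\tilde d,t\beta_d)$. Both are horizontal and have period $t\pi(d)$. They agree at $s_0$: there the assertion is algebraic, and it follows from the complex uniformization, because $t$ fixes the Hodge structure at $s_0$ and lies in $\mathcal K_p$. Hence they agree on the connected space $D$. Evaluating at $d=s$ gives \eqref{eq:cluster}.
\end{proof}

For finite $v$, we shrink $\Omega$ and choose coordinates so that $\DD$ is a polydisc of radius $p$ and $\CO$ is open in the set $\Z_p^d$ of its integral points. In both cases we fix an $\Omega$-invariant norm on $(S\oplus\Z^r)\otimes\Q_v$.

\section{Hecke translates}

Let $q$ be a large parameter. In Case 1, put $\lambda=\theta$ and $\rho=q^{-1}$. In Case 2, Dirichlet's theorem gives primitive vectors $\lambda\in S$ of arbitrarily large Euclidean length $q$ whose line is at $v$-adic distance $O(q^{-2})$ from that of $\theta$. We fix one, and put $\rho=q^{-2}$.

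Let $\ell$ be a prime with $\ell_0<\ell\le(\log q)^2$, to be chosen in \S\ref{sec:proof}. Here $\ell_0$ exceeds $p$ and all the bad primes of the fixed data. Let $j_0$ be the least even integer with
\[
\ell^{j_0}\ge q^{21/20}.
\]
Implied constants are independent of $q$, $\ell$ and $j$.

\subsection{Lattices and measures}

Write $V_\ell=V\otimes\Z_\ell$ and $\Lambda_0=\tV\otimes\Z_\ell$. We use Witt's theorem over $\Z_w$, for an odd prime $w$ \cite[\S4]{Kne}: an isometry between direct summands of a self-dual lattice $\Lambda$ extends to an isometry of $\Lambda$. In our applications, the orthogonal complement of the summand contains a self-dual sublattice of rank at least two. Using reflections in that sublattice, we may take the extension in $\Spin(\Lambda)$. In particular, we obtain the following.

\begin{lemma}\label{lem:witt}
Let $U\subset V\otimes\Q_\ell$ be a nondegenerate subspace. If $\Lambda,\Lambda'\in G(\Q_\ell)\Lambda_0$ satisfy $\Lambda\cap U=\Lambda'\cap U$, then $\Lambda'\in\Spin(U^\perp)(\Q_\ell)\Lambda$, where $U^\perp$ is taken in $\tV\otimes\Q_\ell$. \qed
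\end{lemma}

A lattice $W$ has \emph{level} $j\geq1$ if $\ell^{j+1}V_\ell\subset W\subset\ell^jV_\ell$. Choose an embedding $\iota:V_\ell\to\Z_\ell^r$ that reverses the sign of $Q$, and a self-dual lattice $\Lambda''$ in the orthogonal complement of $V_\ell\oplus\iota V_\ell$. Then
\[
\Lambda_W=(1+\iota)W\oplus(1-\iota)W^\vee\oplus\Lambda''
\]
is self-dual and meets $V\otimes\Q_\ell$ in $W$. For a suitable choice of $\Lambda''$, which adjusts a spinor norm, we have $\Lambda_W=g_W\Lambda_0$ with $g_W\in G(\Q_\ell)$ of denominator $\ell^{O(j)}$.

By weak approximation, every element of $[H]$ has a representative $a$ with $a_v\in\Omega$, and we always use such representatives. Let $e'$ be an algebraic tuple in $\CV_s$ as in \S\ref{sec:coordinates}. By \eqref{eq:cluster}, the point $P(a_f^vg_W,e')$ depends only on the class of $a$. We write it as $P(ag_W,e')$, and let $\mu_{W,e'}$ be the image of the measure on $[H]$ under this map. It is a finitely supported probability measure on $\CY(\Qb)$. By Lemma \ref{lem:witt}, it is unchanged if $\Lambda_W$ is replaced by another lattice in $G(\Q_\ell)\Lambda_0$ that meets $V\otimes\Q_\ell$ in $W$.

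\begin{lemma}\label{lem:measures}
Let $W$ have level $j$.
\begin{enumerate}
\item For $\gamma\in\Gamma$ we have $\gamma_*\mu_{W,e'}=\mu_{\gamma W,\gamma e'}$.
\item At a point of the support of $\mu_{W,e'}$, the values of the $x_i$ have height $O(j\log\ell)$. The other coordinates are linear forms in $e'$ whose coefficients have height $O(j\log\ell)$.
\item If $W=\ell^jV_\ell$ with $j$ even, the support has $O(\ell^{jN(r-1)})$ points.
\item For the same $W$, let $\mu$ be the projection of $\mu_{W,e'}$ to $M(\CC)$, under a fixed complex embedding. Give $M(\CC)$ its invariant metric and probability measure. If $B^\epsilon$ is the $\epsilon$-neighborhood of a set $B$, with $0<\epsilon<1$, then
\[
\mu(B)\le\vol(B^\epsilon)+O\bigl((\ell/\epsilon)^{O(1)}\ell^{-j/4}\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\Gamma$ acts on $\tilde s$ through the level subgroup of $\GSpin(V)$, which commutes with $H$. This gives (1). Since $H$ has finite class number, we may take $a_f^v$ in $h\mathcal K$, with $h$ in a fixed finite set. Then (2) follows from \S\ref{sec:coordinates}.

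In (3) and (4) we may take for $g_W$ the element that acts by $\ell^{\pm j}$ on $(1\pm\iota)V_\ell$ and trivially on the complement. Its double coset contains $O(\ell^{jN(n-N-1)})$ cosets of $\mathcal K_\ell$, which gives (3).

For (4) we use the wavefront argument of Eskin and McMullen \cite{EM}. Let $\mathcal K_1\subset\mathcal K_\ell$ be the kernel of reduction modulo $\ell$. If $k\in\mathcal K_1$ and $w\in V_\ell$ is primitive, then $k^{-1}w$ has a primitive component in $(1+\iota)V_\ell$. Hence $k\Lambda_W$ meets $V\otimes\Q_\ell$ in $W$, and $\mu$ is unchanged when $g_W$ is replaced by $kg_W$.

Now $M(\CC)$ is a quotient of $G(\Q)\backslash G(\A)$. Average over $\mathcal K_1$, over the level subgroups away from $\ell$, and over an $\epsilon$-ball in $G(\R)$. This bounds $\mu(B)$ by an average of matrix coefficients $\langle g_W1_{B^\epsilon},\varphi\rangle$, where $\varphi$ is a $\mathcal K_1$-invariant probability density of $L^2$-norm $O((\ell/\epsilon)^{O(1)})$. By strong approximation, the only $G(\Q_\ell)$-invariant functions are the constants. The uniform decay of matrix coefficients in higher rank \cite[Theorem 1.1]{Oh} bounds the remaining part of each coefficient by $[\mathcal K_\ell:\mathcal K_1](j+1)\ell^{-j/2}\|\varphi\|_2$.
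\end{proof}

\subsection{Clusters}

For $W$ of level $j$, let $J_W=\prod_{w\ne v}J_w\subset I(\A^v)$ be the following compact group. The factor $J_\ell$ is the stabilizer of $\Lambda_W$. For the other finite $w$ we put $J_w=I(\Q_w)\cap\mathcal K_w$, and $J_\infty=I(\R)$ if $v$ is finite. Let
\[
\Omega(\rho)=\{t\in\Omega:|t\theta-\theta|\le C_0\rho\},
\]
where $C_0$ is a large constant.

\begin{prop}\label{prop:clusters}
Let $W$ have level $j\ge j_0$. If $q$ is large, then every closed subset $\CG\subset[H]$ satisfies
\[
\vol_{[I]}\bigl(\CG\,J_W\,\Omega(\rho)\bigr)\ge\vol_{[H]}(\CG)-q^{-1}.
\]
\end{prop}

\begin{proof}
\textit{Step 1: reduction to one vector.} In Case 1, put $y_1=\lambda$. In Case 2, complete $\lambda$ to a basis $\lambda,\lambda'$ of $S$, let $y_1$ be the projection of $\lambda'$ orthogonally to $\lambda$, and put $y_2=\lambda$. In that case $y_1$ has Euclidean length $\asymp q^{-1}$. Put $U_0=\Q^r$, $U_i=U_{i-1}\oplus\Q y_i$ and $H_i=\Spin(U_i)$, so that $H_0=H$ and $H_\kappa=I$.

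Let $B_i\subset H_i(\A)$ be the product of $J_W\cap H_i(\A^v)$ with the following set at $v$:
\[
\Omega\cap H_i(\Q_v)\ \text{ if } i<\kappa,\qquad \{t\in\Omega:|t\lambda-\lambda|\le\rho|\lambda|\}\ \text{ if } i=\kappa.
\]
Then $B_1\cdots B_\kappa\subset J_W\Omega(\rho)$. It suffices to prove that the image of the probability measure on $[H_{i-1}]\times B_i$ in $[H_i]$ is within $O(q^{-2})$ of the invariant measure, in total variation.

\textit{Step 2: the second moment.} Let $E=B_i^{-1}y_i=\prod_wE_w$, a subset of the adelic sphere $Q=Q(y_i)$ in $U_i$. By unfolding, the measure in question has density $\Theta/\Theta_0$, where
\[
\Theta(a)=\#\{y\in H_i(\Q)y_i:a^{-1}y\in E\},\qquad\Theta_0=\int_{[H_i]}\Theta .
\]
Spin groups have Tamagawa number one, so Siegel's formula \cite{Wei} identifies $\Theta_0$ with the Tamagawa volume of $E$.

Let $\varphi=\prod\varphi_w$ be the density on $\A$ of the inner product $(y,y')$, for $y,y'$ independent and uniformly distributed in $E$. Two rational points $y'\ne\pm y$ of the sphere span a nondegenerate plane. Siegel's formula for such pairs shows that those with $(y,y')=b$ contribute at most $\Theta_0^2\varphi(b)$ to $\int\Theta^2$. Summing over $b\in\Q$ by Poisson's formula, which is justified by \eqref{eq:local} below, we obtain
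\begin{equation}\label{eq:variance}
\int_{[H_i]}\Bigl(\frac{\Theta}{\Theta_0}-1\Bigr)^2\le\frac2{\Theta_0}+\sum_{\xi\in\Q^\times}\prod_w|\widehat\varphi_w(\xi)|.
\end{equation}

\textit{Step 3: local estimates.} Let $\mu$ be a probability measure on the unit ball of a quadratic space of dimension $n'\le n$ over $\Q_w$, and let $\psi$ be the standard additive character. For $|\zeta|_w>1$ and functions $a,a'$ of modulus one, the Cauchy--Schwarz inequality and Plancherel's formula give
\begin{equation}\label{eq:bilinear}
\Bigl|\iint a(z)a'(z')\psi(\zeta(z,z'))\,d\mu\,d\mu\Bigr|\ll|\zeta|_w^{n'/2}\sup_z\mu\bigl(B(z,|\zeta|_w^{-1})\bigr).
\end{equation}
The constant is $1$ for a self-dual lattice. We deduce that
\begin{equation}\label{eq:local}
|\widehat\varphi_w(\xi)|\le A_w\max(1,R_w^2|\xi|_w)^{-r/4},\qquad\prod_wA_w\ll1,
\end{equation}
for scales $R_w$ that we now specify.

Suppose first that $w=\ell$. Let $\Lambda=\Lambda_W$, and let $P\subset P'$ be the intersections of $W$ with $U_i^\perp$ and $U_{i-1}^\perp$. Then $P'=P+\Z_\ell z_0$, where $z_0=z^\perp+cy_i$ with $z^\perp\perp U_i$. Since $S\otimes\Z_\ell$ is an orthogonal summand of $V_\ell$, the number $R_\ell=|c|_\ell^{-1}$ is $\ell^j$ or $\ell^{j+1}$. By Witt's theorem, $y\mapsto z^\perp+cy$ identifies $E_\ell$ with the set of $z\in\Lambda$ such that
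\[
z-z_0\perp P,\qquad Q(z)=Q(z_0),\qquad z\notin P+\ell\Lambda .
\]
These are the $\Z_\ell$-points of a smooth scheme of relative dimension $d\ge r$, which has at least $(1-\ell^{-2})\ell^d$ points modulo $\ell$. So a residue class modulo $\ell^k$ has mass at most $2\ell^{-kr}$. Since $(z,z')-c^2(y,y')$ is constant, \eqref{eq:bilinear} gives \eqref{eq:local} with $A_\ell=1$.

At the other finite primes, take $\Lambda=(S\oplus\Z^r)\otimes\Z_w$ and replace $W$ by $S\otimes\Z_w$. Then $z_0$ is $\lambda'$ or $\lambda$, and $R_w=1$. Outside a fixed finite set, the same argument gives $A_w=1$. At the remaining primes, the orbit of $z_0$ is the corresponding smooth variety intersected with a union of balls of fixed radius. The smoothness is uniform in $\lambda$, since the bases of $S\otimes\Z_w$ form a compact set. Hence $A_w\ll1$.

At the real place we take for $R_\infty$ the length of $y_i$, and apply \eqref{eq:bilinear} to the unit sphere. Finally, if $i=\kappa$, the set $E_v$ is a cap of relative radius $\rho$. We then multiply $R_v$ by $\rho$, and apply \eqref{eq:bilinear} after translating and rescaling the cap.

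\textit{Step 4: conclusion.} For each $i$, in both cases, we have
\[
R:=\prod_wR_w\gg\ell^j/q\ge\ell^{j/21},\qquad\prod_w\min(1,R_w)\gg q^{-2}.
\]
By the product formula, $\prod_w\max(1,R_w^2|\xi|_w)\gg\max(R^2,q^{-4}e^{h(\xi)})$. Since $\sum_\xi e^{-3h(\xi)}$ converges, the sum in \eqref{eq:variance} is $O(q^{12}R^{6-r/2})$.

The descriptions in Step 3 also give the local volumes of $E$. Scaling contributes $R_w^{\dim U_i-2}$, the lattice $\Lambda\cap U_i$ contributes $|\operatorname{disc}P|_w^{1/2}$, and the cap contributes one more factor $\rho$. Thus
\[
\Theta_0\gg R^{r-1}\ell^{-N(j+1)}q^{-3}.
\]
As $r\ge1000N$, the right-hand side of \eqref{eq:variance} is $O(q^{-4})$.
\end{proof}

\subsection{A zero estimate}

For a polynomial $f$ on $\CY$, put
\[
\beta_f(W,T)=\mu_{W,e'}\{P:\ord_Pf\ge T\}.
\]

\begin{prop}\label{prop:zero}
There is a constant $A'$ with the following property. Let $f$ be nonzero on $\CY$, of bidegree $(k,L)$ with $(L+1)^{\nu n}\le q^{2Nn}\le k/4$. If $q$ is large, $j$ is even and $\ell^j\ge q^{A'}$, then $\beta_f(\ell^jV_\ell,k/2)<1/2$ for every $e'$.
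\end{prop}

\begin{proof}
Regard $f$ as a section of $\mathcal E\otimes\mathcal L^{k+bL}$, where $\mathcal E$ is the flat bundle of functions of degree $L$ on the varieties of tuples $e'$. Its rank is at most $q^{2Nn}$. The derivatives of $f$ generically span a flat subbundle $\mathcal E'$, of rank $R$ say, and those of order less than $R$ suffice.

By Borel's density theorem, the monodromy of $M$ is Zariski dense in $\SO(\tV)$. So the fibers of $\mathcal E'$ are stable under $\SO(\tV)$, and $\det\mathcal E'$ is trivial. The exterior product of $R$ independent derivatives is therefore a nonzero modular form $\mathcal W$ of weight $O(Rk)$.

Suppose that $\ord_Pf\ge k/2$, where $P=(y,l,e')$. Evaluation at the horizontal continuation of $e'$ is a horizontal linear form on $\mathcal E'$. It is nonzero, because $\SO(\tV)$ is transitive on tuples. Completing it to a horizontal basis of the dual, we see that $\mathcal W$ vanishes at $y$ to order at least $k/2-R\ge k/4$.

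Let $B$ be the set of these points $y$, and suppose that $\mu(B)\ge1/2$. Put $\epsilon=q^{-2Nn}$. If $A'$ is large, Lemma \ref{lem:measures}(4) gives $\vol(B^\epsilon)\ge1/4$. So a fixed compact subset of $M(\CC)$ contains $\gg\epsilon^{-2m}$ disjoint $\epsilon$-balls centered in $B$. By Lelong's inequality, the divisor of $\mathcal W$ has volume $\gg k\epsilon^{2m-2}$ in each of them. Its total volume in the compact set is $O(Rk)$. Hence $q^{4Nn}\ll q^{2Nn}$, which is false for large $q$.
\end{proof}

\section{Proof of the main proposition}\label{sec:proof}

\subsection{The auxiliary polynomial}

Put $A=2Nn+1$. In Case 2, Lemma \ref{lem:approx}, with $\Delta=\lfloor q^{9/5}\rfloor$ and $\eta_0=q^A$, gives an algebraic point $e'$ on the $K$-Zariski closure of $e$ in $\CV_s^\nu$. It has the same Gram matrix as $e$, which is nondegenerate. Write $\delta=[K(e'):K]$ and $U_\gamma=\log^+\|\gamma e'-e\|_v^{-1}$ for $\gamma\in\Gamma$. The lemma provides a number $\eta$ with
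\begin{equation}\label{eq:approx}
q^A\le\eta\le q^{A+2},\qquad\delta\ll q^{9/5},\qquad h(e')\ll\eta q^{-9/5},\qquad\int_\Gamma U_\gamma\,d\gamma\gg\eta .
\end{equation}
In Case 1, take $e'=e$, $\delta=1$, $\eta=q^A$ and $U_\gamma=\infty$. In both cases $\rho^{-1}\gg\delta q^{1/5}$.

The stabilizer of $e'$ has index $\delta$ in $\Gamma$, so it has at most $\delta$ orbits on $\prod O_\ell$. It is therefore transitive on all but at most $\log_2\delta$ of the factors. We choose $\ell\le(\log q)^2$ so that it is transitive on $O_\ell$. Put
\[
L=\lceil\ell^{j_0N/\nu}\rceil,\qquad k=\lfloor\eta q^{-1/40}\rfloor .
\]
These satisfy the inequalities of Proposition \ref{prop:zero}. In Case 2 we have $N/\nu\le5/3$, so that $L\le q^{7/4+o(1)}$. Hence $Lh(e')\ll k$ in both cases.

We seek a polynomial $f$ over $K$, of bidegree $(k,L)$, with
\begin{equation}\label{eq:start}
\beta_f(\ell^{j_0}V_\ell,k)=1 .
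\end{equation}
There are $\gg k^mL^{\nu r}\ge k^m\ell^{j_0Nr}$ monomials of this bidegree that are linearly independent on $\CY$. By homogeneity, vanishing to order $k$ along the leaf at one point imposes $O(k^m)$ linear conditions. By Lemma \ref{lem:measures}(3), the conditions in \eqref{eq:start} and their conjugates number $O(\delta k^m\ell^{j_0N(r-1)})$, which is less than half the number of unknowns.

Each condition has height $O(k\log q)$, by \eqref{eq:derivatives} and Lemma \ref{lem:measures}(2). The solution space is defined over $K$. Siegel's lemma \cite{BV} therefore gives a solution $f$, nonzero on $\CY$, with $h(f)\ll k\log q$.

\subsection{Extrapolation}

Let $j_1>j_0$ be the least even integer with $\ell^{j_1}\ge q^{A'}$. Choose $\phi_1,\dots,\phi_N\in O_\ell$ forming a basis of $V/\ell V$, and put
\[
W_{j,i}=\ell^j\{w\in V_\ell:(w,\phi_1)\equiv\dots\equiv(w,\phi_i)\equiv0\bmod\ell\}.
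\]
Since $W_{j,N}=W_{j+1,0}$, these lattices lead from $\ell^{j_0}V_\ell$ to $\ell^{j_1}V_\ell$ in $n_0=N(j_1-j_0)\ll\log q$ steps. Put $\tau=1/(10n_0)$ and $T_1=\lfloor k/(2n_0)\rfloor$.

\begin{lemma}\label{lem:step}
Let $W'=W_{j,i-1}$ and $W=W_{j,i}$, with $j_0\le j<j_1$, and let $T_1\le T\le k$. If $q$ is large, then
\[
\beta_f(W,T-T_1)\ge\beta_f(W',T)-3\tau .
\]
\end{lemma}

\begin{proof}
Put $\beta=\beta_f(W',T)$ and $\Gamma_i=\{\gamma\in\Gamma:\gamma\phi_i\equiv\lambda_1\bmod\ell\}$. Throughout, $f_\alpha=\partial^\alpha f$ denotes a derivative of order less than $T-T_1$.

\textit{Step 1: zeros on the discs.} Fix $\gamma\in\Gamma_i$. The lattices $\gamma W$ and $\gamma W'$ have the same intersection with $S^\perp$. By Lemma \ref{lem:witt}, there is $b\in I(\Q_\ell)$ with $b\Lambda_{\gamma W}=\Lambda_{\gamma W'}$.

Let $\CG$ be the set of $a'\in[H]$ such that $f$ has order at least $T$ at $P(a'g_{\gamma W'},\gamma e')$. It has measure $\beta$, by Lemma \ref{lem:measures}(1). By Proposition \ref{prop:clusters}, the set
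\[
\mathcal Z=\CG\,J_{\gamma W'}\,\Omega(\rho)\,b\subset[I]
\]
has measure at least $\beta-q^{-1}$. It is invariant under $J_{\gamma W}=b^{-1}J_{\gamma W'}b$.

For $a\in[I]$, let $d(a)$ be the measure of $\{o\in\Omega:ao\in\mathcal Z\}$. The set $\{d<\tau\}$ is invariant under $J_{\gamma W}\Omega$, and has measure at most $1-\beta+q^{-1}+\tau$. We apply Proposition \ref{prop:clusters} to its preimage in $[H]$. This shows that $d(a)\ge\tau$ for $a$ in a subset of $[H]$ of measure at least $\beta-2\tau$.

Fix such an $a$, and put $g=a_f^vg_{\gamma W}$. Suppose that $ao\in\mathcal Z$. Then $ao\in ta'J_{\gamma W'}\Omega(\rho)b$ for some $t\in I(\Q)$ and some representative $a'$ of an element of $\CG$. At $v$, this gives $t\in\Omega$ and $|t\theta-a_vo\theta|\ll\rho$. Away from $v$, it gives $t^{-1}g\in a'g_{\gamma W'}\mathcal K$. By \eqref{eq:cluster},
\[
\Psi_{g,\,t\gamma e'}(t\theta)=P(a'g_{\gamma W'},\gamma e').
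\]
Hence $f_\alpha\circ\Psi_{g,\,t\gamma e'}$ vanishes to order at least $T_1$ at $t\theta$. As $o$ varies, the $O(\rho)$-neighborhood of the points $t\theta$ has measure at least $\tau$ in $\CO$.

\textit{Step 2: the Schwarz lemma.} By Lemma \ref{lem:discs}, the function $F=f_\alpha\circ\Psi_{g,e}$ is bounded on $\DD$ by $\exp(O(k\log q))$. Suppose that $U_\gamma>0$. Since $te=e$, each function $f_\alpha\circ\Psi_{g,\,t\gamma e'}$ differs from $F$ by at most $\exp(O(k\log q)-U_\gamma)$, and so does $f_\alpha\circ\Psi_{g,\gamma e'}$. Lemma \ref{lem:schwarz} now gives
\begin{equation}\label{eq:small}
\log|f_\alpha(P(g,\gamma e'))|_v\le O(k\log q)-c\tau m_\gamma,\qquad m_\gamma=\min\Bigl(U_\gamma,\frac{T_1}{\rho|\log\rho|}\Bigr),
\end{equation}
with a constant $c>0$.

\textit{Step 3: the product formula.} By the choice of $\ell$, the set $\Gamma_i$ contains a proportion at least $\ell^{-N}$ of each left coset of the stabilizer of $e'$. By \eqref{eq:approx} and the bound $\rho^{-1}\gg\delta q^{1/5}$,
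\[
\int_{\Gamma_i}m_\gamma\,d\gamma\gg\ell^{-N}\min\Bigl(\eta,\frac{T_1}{\delta\rho|\log\rho|}\Bigr)=\ell^{-N}\eta .
\]

For each $\gamma\in\Gamma_i$ with $m_\gamma>0$, the bound \eqref{eq:small} holds at $\gamma P$, for all $\alpha$, for $P$ in a set of $\mu_{W,e'}$-measure at least $\beta-2\tau$. We average over $\gamma$ with weights $m_\gamma$. For $P$ in a set of measure at least $\beta-3\tau$, the bound then holds at $\gamma P$ for a set of $\gamma$ carrying a proportion at least $\tau$ of the total weight.

For such a point $P$, the algebraic number $y=f_\alpha(P)$ has height $O(k\log q)$, by \eqref{eq:derivatives} and Lemma \ref{lem:measures}(2). If $y\ne0$, the product formula gives
\[
\tau^2\ell^{-N}\eta\ll k\log q .
\]
This is false for large $q$, because $\eta\ge kq^{1/40}$, while $\ell$ and $\tau^{-1}$ are bounded by powers of $\log q$. So $f_\alpha(P)=0$ for all $\alpha$.
\end{proof}

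\begin{proof}[Proof of Proposition \ref{prop:main}]
Starting from \eqref{eq:start}, apply Lemma \ref{lem:step} $n_0$ times. We obtain $\beta_f(\ell^{j_1}V_\ell,k/2)\ge7/10$, which contradicts Proposition \ref{prop:zero}.
\end{proof}

\appendix

\section{Two auxiliary lemmas}

\subsection{A Schwarz lemma with approximate zeros}

We keep the notation $\CO\subset\DD$ of Lemma \ref{lem:discs}.

\begin{lemma}\label{lem:schwarz}
Let $F$ be analytic on $\DD$ with $|F|\le1$, and let $\rho$ be small. Let $Z\subset\CO$ be a set whose $O(\rho)$-neighborhood has measure at least $\tau$. Assume that for each $z\in Z$ there is an analytic function $F_z$ that vanishes to order at least $T\ge1$ at $z$ and satisfies $|F-F_z|\le e^{-U}$ on $\DD$. Then, for a constant $c>0$,
\[
-\log|F(\theta)|\ge c\tau\min\Bigl(U,\frac T{\rho|\log\rho|}\Bigr)-1 .
\]
\end{lemma}

\begin{proof}
We may assume that $F(\theta)\ne0$ and $U\ge3$.

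Let $v$ be finite. For a ball $B$ centered in $\Z_p^d$, let $|F|_B$ be the supremum of $|F|$ on $B(\CC_p)$, and let $n(B)$ be the degree of the normalized reduction of $F$ on $B$. For the unit ball $B_0$, put $N_0=-\log|F|_{B_0}\le-\log|F(\theta)|$. Since $\DD$ has radius $p$, we have $n(B_0)\log p\le N_0$.

Let $B'\subset B$ be a ball of $1/p$ times the radius, and let $\mu$ be the multiplicity of the reduction at the corresponding point of $\F_p^d$. Then $n(B')\le\mu$ and $|F|_{B'}\ge p^{-\mu}|F|_B$. The average of $\mu$ is at most $n(B)/p$, by the Schwartz--Zippel lemma with multiplicities \cite{DKSS}. So over the balls of radius $p^{-i}$, the average of $n(B)$ is $O(N_0p^{-i})$, and that of $-\log|F|_B$ is $O(N_0)$.

If $B$ contains $z\in Z$, then either $|F|_B\le e^{-U}$, or $F$ and $F_z$ have the same reduction and $n(B)\ge T$. Taking $p^{-i}\asymp\rho$ gives $\tau\ll N_0/U+N_0\rho/T$, as required.

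Let $v$ be archimedean. Put $u=\max(\log|F|,-U)$ and $N_0=-u(\theta)$. Let $u_\epsilon(z)$ be the supremum of $u$ on the complex $\epsilon$-ball around $z$. We claim that
\begin{equation}\label{eq:psh}
\int_\CO|u|\ll N_0,\qquad\int_\CO(u_\epsilon-u)\ll N_0\,\epsilon|\log\epsilon| .
\end{equation}

Consider first a subharmonic function $w\le0$ on $\{|z|<4\}\subset\CC$, and put $N_1=-\sup_{|z|\le2}w$. On $\{|z|\le2\}$, it is the sum of a logarithmic potential of mass $O(N_1)$ and a harmonic function of $C^1$-norm $O(N_1)$. Hence
\[
\int_{-1}^1|w|\ll N_1,\qquad\int_{-1}^1(w_\epsilon-w)\ll N_1\epsilon|\log\epsilon|\le\epsilon|\log\epsilon|\int_{-1}^1|w|.
\]
Now cover $\CO$ by finitely many polydiscs in which it is the real locus. Apply these two inequalities in one variable at a time, noting that partial suprema of $u$ are plurisubharmonic in the remaining variables. The first inequality, used along chains of overlapping polydiscs starting at $\theta$, gives the first bound in \eqref{eq:psh}. The second inequality then gives the other.

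Take for $\epsilon$ a large multiple of $\rho$. At a point within $O(\rho)$ of $z\in Z$, the ordinary Schwarz lemma for $F_z$ gives $u\le\max(-U,u_\epsilon-T\log4)+\log3$. By \eqref{eq:psh}, it follows that $\tau\ll N_0/U+N_0\rho|\log\rho|/T$.
\end{proof}

\subsection{Algebraic approximation on a curve}

\begin{lemma}\label{lem:approx}
Let $e$ be a point of affine space over a finite extension of $\Q_v$ whose $K$-Zariski closure $Z$ is a curve. Let $\Delta$ be a large integer and let $\eta_0\ge\Delta$. Then there are $e'\in Z(\Qb)$ and $\eta\in[\eta_0,3\Delta\eta_0]$ with
\[
[K(e'):K]\ll\Delta,\qquad h(e')\ll\eta/\Delta,\qquad\int_\Gamma\log^+\|\gamma e'-e\|_v^{-1}\,d\gamma\gg\eta .
\]
\end{lemma}

\begin{proof}
Let $\vartheta$ be a transcendental coordinate of $e$. The box principle gives a nonzero polynomial $P\in\Z[X]$, of degree at most $\Delta$ and height at most $\eta_0$, with $-\log|P(\vartheta)|_v\gg\Delta\eta_0$. Degrees and logarithmic Mahler measures are additive. So some primitive irreducible factor $P_1$, of degree $d$ and logarithmic Mahler measure $m_1\le2\eta_0$, satisfies
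\[
-\log|P_1(\vartheta)|_v\gg d\eta,\qquad\text{where }\eta=\eta_0+\Delta m_1/d .
\]
Its roots $\alpha$ have height at most $\eta/\Delta$, and $\sum_\alpha\log^+|\vartheta-\alpha|_v^{-1}\gg d\eta$.

The chosen coordinate is \'etale on $Z$ at the generic point $e$. So each root $\alpha$ close to $\vartheta$ lifts to a point of $Z$ at distance $O(|\vartheta-\alpha|_v)$ from $e$. The points of $Z$ above the roots form $O(1)$ orbits under $\Gamma$, each of size $\asymp d$ and of height $O(\eta/\Delta)$. One of these orbits has the required property.
\end{proof}

\begin{thebibliography}{BDGP96}

\bibitem[AF]{AF} G. Ancona and D. Fr\u{a}\c{t}il\u{a}, \emph{Algebraic classes in mixed characteristic and Andr\'e's $p$-adic periods}, preprint, 2022.

\bibitem[And89]{And89} Y. Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.

\bibitem[And95]{And95} Y. Andr\'e, \emph{Th\'eorie des motifs et interpr\'etation g\'eom\'etrique des valeurs $p$-adiques de $G$-functions}, London Math. Soc. Lecture Note Ser. 215 (1995), 37--60.

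\bibitem[And96]{And96} Y. Andr\'e, \emph{$G$-fonctions et transcendance}, J. Reine Angew. Math. 476 (1996), 95--125.

\bibitem[Bak75]{Bak} A. Baker, \emph{Transcendental number theory}, Cambridge University Press, 1975.

\bibitem[BDGP96]{BDGP} K. Barr\'e-Sirieix, G. Diaz, F. Gramain and G. Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. 124 (1996), 1--9.

\bibitem[Bom81]{Bom} E. Bombieri, \emph{On $G$-functions}, Recent progress in analytic number theory, Vol. 2, Academic Press, 1981, 1--67.

\bibitem[BV83]{BV} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma}, Invent. Math. 73 (1983), 11--32.

\bibitem[CT12]{CT} A. Cadoret and A. Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations, I}, Duke Math. J. 161 (2012), 2605--2634.

\bibitem[Chu84]{Chu} G. V. Chudnovsky, \emph{Contributions to the theory of transcendental numbers}, Amer. Math. Soc., 1984.

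\bibitem[DO26]{DO} G. A. Dill and N. Ottolini, \emph{On the Zilber--Pink conjecture for complex semiabelian varieties}, arXiv:2612.22379.

\bibitem[DKSS13]{DKSS} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. 42 (2013), 2305--2328.

\bibitem[EM93]{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993), 181--209.

\bibitem[FC90]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[HW22]{HW} A. Huber and G. W\"ustholz, \emph{Transcendence and linear relations of $1$-periods}, Cambridge University Press, 2022.

\bibitem[Kne02]{Kne} M. Kneser, \emph{Quadratische Formen}, Springer, 2002.

\bibitem[MP16]{MP} K. Madapusi Pera, \emph{Integral canonical models for Spin Shimura varieties}, Compos. Math. 152 (2016), 769--824.

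\bibitem[Oh02]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002), 133--192.

\bibitem[Ope26a]{OAa} OpenAI, \emph{Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$}, preprint, September 2026.

\bibitem[Ope26b]{OAb} OpenAI, \emph{Effective Zilber--Pink for mixed Shimura varieties}, preprint, December 2026.

\bibitem[Pap25]{Pap} G. Papas, \emph{On the $v$-adic values of $G$-functions}, arXiv preprint, October 2025.

\bibitem[RW97]{RW} D. Roy and M. Waldschmidt, \emph{Approximation diophantienne et ind\'ependance alg\'ebrique de logarithmes}, Ann. Sci. \'Ecole Norm. Sup. 30 (1997), 753--796.

\bibitem[Ser00]{Ser} J.-P. Serre, \emph{Lettre \`a Marie-France Vign\'eras du 10/2/1986}, \OE uvres, Vol. IV, Springer, 2000.

\bibitem[Wei82]{Wei} A. Weil, \emph{Adeles and algebraic groups}, Birkh\"auser, 1982.

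\bibitem[Zar00]{Zar} Yu. G. Zarhin, \emph{Hyperelliptic Jacobians without complex multiplication}, Math. Res. Lett. 7 (2000), 123--132.

\end{thebibliography}

\end{document}
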